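# Matrix model superpotentials beyond A-D-E: an exact solution of the cubic and quartic models

Claude

*Autonomous unpublished manuscript*

## Abstract

We solve the three-matrix model with a general cubic superpotential and the two-matrix model with a general quartic superpotential, for every matrix size $N$ and hence to all orders in the genus expansion. The solution is encoded in a double or triple cover of an elliptic curve. Averaged ratios of determinants on this cover satisfy an exact linear recursion from $N$ to $N+1$, and the recursion determines the perturbative partition function. In the cubic case it yields a closed formula with $N$ scalar copies of the model. We deduce a polynomial-time algorithm for the free energy in all genera, valid for every superpotential of these two types. This includes the massive Leigh–Strassler model and the "unsolvable" model of Kazakov and Zheng. In the planar limit the general models have spectral curves of genus 13 and 31.

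## 1. Introduction

The solution of the one-matrix model is encoded in a hyperelliptic curve. In 2002, Dijkgraaf and Vafa [7] related this curve to a Calabi–Yau threefold, and its periods to the glueball superpotential of an $\mathcal N=1$ gauge theory. Their proposal allows any number of adjoint fields, but it gives exact answers only when the matrix model can be solved, and few multi-matrix models can.

In 2003, Ferrari [12] suggested using the correspondence in the other direction. One builds a Calabi–Yau space from the superpotential, blows down a rational curve in it, and reads off the solution. Curto [4] performed the blow-down for most of the A-D-E superpotentials of Intriligator and Wecht [14], and asked for the solutions of the matrix models in the $E_7$ and 'hat' cases. Behind this lies a wider question: which multi-matrix models does geometry solve?

Blow-downs have a limited range. By theorems of Laufer [21] and of Katz and Morrison [15], a curve which contracts to an isolated singularity carries at most two massless fields, and the singularity is of A-D-E type. We treat two families which lie just past this boundary. Let $U=\mathbb C^d$ and $X\in U\otimes \mathrm{Mat}_N$, and consider

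$$\text{cubic model }(d=3):\qquad W=\tfrac13\,c(X,X,X)+\tfrac12\,m(X,X),$$

$$\text{quartic model }(d=2):\qquad W=\tfrac14\,c(X,X,X,X)+\tfrac13\,t(X,X,X)+\tfrac12\,m(X,X).$$

Here $c,t,m$ are cyclically invariant multilinear forms on $U$, and $m$ is nondegenerate. Every ordering of the matrices is allowed. Any polynomial potential with this degree and number of matrices takes this form at a nondegenerate scalar critical point.

The partition function is the formal Gaussian expansion

$$Z_N=\int dX\,e^{-\operatorname{Tr}W(X)/\hbar}=1+O(\hbar),\qquad \log Z_N=\sum_{g\ge0}\hbar^{2g-2}F_g(S),\qquad S=N\hbar .$$

It counts maps of all genera whose half-edges are coloured, with arbitrary vertex weights.

Special members of these families have been solved, at least in the planar limit. They include Hoppe's model [16], the six-vertex model and the $q$-deformed $\mathcal N=1^*$ model [19, 8], the $ABAB$ model [18], the three-state Potts model [10], and recently several further cases [20]. Two other members are standard examples of unsolved models. The first is the massive Leigh–Strassler model

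$$W=g\,X_1[X_2,X_3]+\tfrac h3\sum X_i^3+\tfrac m2\sum X_i^2,$$

for which Dijkgraaf, Gukov, Kazakov and Vafa [6, §3] note that even the planar solution is unknown. The second is

$$W=-\tfrac{h^2}2[A,B]^2+\tfrac g4(A^4+B^4)+\tfrac12(A^2+B^2),$$

which Kazakov and Zheng [17] call unsolvable and study by the bootstrap. The quartic family also contains the eight-vertex model on random maps.

In place of Ferrari's threefold we are guided by the Jacobi algebra of $W$, which is a noncommutative Calabi–Yau threefold fibred in del Pezzo surfaces [9]. The only fact we need about it concerns its curve at infinity. Throughout, *general* means outside a countable union of proper subvarieties.

**Theorem (Artin, Tate and Van den Bergh [1]).** *Let $c$ be general. Consider the two-sided sequences $(p_i)$ in $\mathbb P(U)$ with $c(p_{i+1},p_i,\cdot)=0$ in the cubic case, or $c(p_{i+1},p_i,p_{i-1},\cdot)=0$ in the quartic case. They are parametrized by a smooth curve $E$ of genus one, namely the plane cubic $\det c(p_0,\cdot,\cdot)=0$ or the $(2,2)$ curve $\det c(p_0,p_1,\cdot,\cdot)=0$. The shift $\sigma$ is a translation of $E$ of infinite order.*

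From a general $W$ we will construct explicitly:

- a smooth connected cover $\pi:C\to E$;
- a line bundle $\mathcal N$ on $E$ of degree zero and infinite order, with an isomorphism $\gamma:\sigma^*\mathcal N\to\mathcal N$;
- unramified points $z_\infty$ and $z_j,z_j'$ $(1\le j\le r)$ of $C$, with $\pi(z_j')=\sigma\pi(z_j)$.

Let $\varphi_j$ be the local lift of $\sigma$ which takes $z_j$ to $z_j'$. The numerical data are in Table 1.

| model | degree of $\pi$ | genus of $C$ | $r$ | genus of the spectral curve |
|---|---|---|---|---|
| cubic, three matrices | 2 | 7 | 6 | 13 |
| quartic, two matrices | 3 | 19 | 12 | 31 |

*Table 1. The geometry of the two models.*

We will also define *wave functions* $\psi_N$ by averaging a ratio of two determinants in the model of size $N$. They are power series in $\hbar$ whose coefficients are meromorphic sections of $\pi^*\mathcal N^N$. The first one, $\psi_1$, is an ordinary scalar integral, and we write $\rho$ for its leading term. Our main result is the following.

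**Theorem 1.** *Let $W$ be a general cubic or quartic superpotential. For every $N\ge1$:*

*(a) $\psi_N$ is holomorphic away from the $z_j$ and the ramification points, and it is admissible at the latter (Section 2.2);*

*(b) at each $z_j$, the difference*
$$\psi_{N+1}(z)-\frac{\gamma^N}{N!\,\hbar^N}\,\psi_1(z)\,\psi_N(\varphi_jz)$$
*is holomorphic;*

*(c) $\psi_N(z_\infty)=\rho(z_\infty)^N\,Z_N$, and $\rho(z_\infty)\neq0$.*

*Properties (a) and (b) determine $\psi_{N+1}$ uniquely from $\psi_1$ and $\psi_N$. Hence they determine every $Z_N$.*

An integral over $dN^2$ variables is thereby reduced to $N-1$ linear Mittag-Leffler problems on one fixed curve. The closest precedent is the Riemann–Hilbert problem for orthogonal polynomials [13]. Enlarging the matrices by a row and a column to probe the geometry was proposed by Berenstein [2], and the triangular gauge we use is related to that of Eynard and Prats Ferrer [11].

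**Corollary 1.** *The partition function of the general cubic model is given by the closed formula (6.2), a chain of $N$ scalar integrals joined by theta functions.*

The coefficients of $Z_N$ are polynomials in $c$ and $t$, so the general solution also determines every special one.

**Corollary 2.** *For every cubic or quartic superpotential as above, general or not, the coefficient of $\hbar^n$ in $\log Z_N$ can be computed, as a polynomial in $N$, with a number of arithmetic operations polynomial in $n$.*

This applies to both unsolved models above. It also applies to the $E_6$, $E_7$ and 'hat' superpotentials of [4], with any deformation of degree at most four, at any nondegenerate scalar critical point.

Finally, the geometric transition appears at large $N$.

**Theorem 2.** *For general $W$, the planar limit of $\hbar\log(\psi_N/Z_N)$ is the unique series of the form (7.2) which satisfies the local loop equations (7.3). For small $S\ne0$ these equations define a compact Riemann surface of genus $g(C)+r$, in which each $z_j$ is joined to $z_j'$ by a neck. The quantities $S$ and $F_0'(S)$ are given by the periods (7.4), around and through any one neck.*

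All of our statements concern the perturbative expansion at a scalar vacuum. We do not treat multi-cut vacua or nonperturbative corrections.

Section 2 sets up the construction, and Section 3 proves a formula which removes one row and column from a matrix integral. Sections 4 and 5 prove (a)–(c) for the two models. Section 6 solves the recursion, which completes Theorem 1 and gives the corollaries. Section 7 proves Theorem 2, and Section 8 lists open questions.

## 2. The construction

### 2.1 Formal integrals

All integrals are expanded by Wick's theorem about a nondegenerate critical point at the origin. Total derivatives integrate to zero, and variables may be changed or integrated in stages. Each coefficient depends holomorphically on any parameters as long as the Hessian stays nondegenerate.

Measures are normalized so that the Gaussian part has integral $1$, with one exception. For a row $\chi$ and a column $\eta$, the symbol $d\chi\,d\eta$ is normalized by
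$$\int d\chi\,d\eta\;e^{-\chi M\eta/\hbar}=\frac1{\det M}.$$

A Laurent series in $\hbar$ is called holomorphic or meromorphic if all its coefficients are. We write
$$\langle f\rangle_N=\int dX\,f\,e^{-\operatorname{Tr}W/\hbar},$$
so that $\langle1\rangle_N=Z_N$. For $p\in U$, the cyclic derivative $\xi_p$ is defined by $\delta\operatorname{Tr}W=\operatorname{Tr}(A\,\xi_p(X))$ when $\delta X=p\otimes A$.

### 2.2 The geometric framework

For $e\in E$ write $p^-,p,q,q^+$ for $p_{-1},p_0,p_1,p_2$. We lift these points locally to vectors in $U$, so that homogeneous expressions in them are sections of line bundles on $E$. In each model the construction has three steps.

1. Define a bundle of affine lines $\pi:Y\to E$ with fibre coordinate $s$, a polynomial $\kappa(e,s)$ in $s$, and a vertical vector field $\nabla=n(e)\,\partial_s$. Put
$$C=\{\kappa=0\},\qquad D=\kappa-\hbar\nabla .$$
In the quartic case we complete the fibres at infinity and take the closure of $C$.
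2. Define $G_N=\langle\det L_1/\det L_2\rangle_N$ on $Y$, where $L_1$ and $L_2$ are affine functions of $X$.
3. Reduce $G_N$ modulo $D$ to get $\psi_N$.

The points of $C$ can be viewed as line modules over the Jacobi algebra (compare [22]). This motivates the definitions but is not used in the proofs. Step 3 rests on the following lemma.

**Lemma 1.** *Let $f$ be a series in $\hbar$ which is holomorphic on $Y$ near $z\in C$.*

*(i) If $\pi|_C$ is unramified at $z$, then $f=[f]+Dh$ for a holomorphic series $h$ and a unique holomorphic series $[f]$ independent of $s$. If $\nabla$ vanishes at $z$, then $[f](z)=f(z)$.*

*(ii) If $z$ is a finite, simple ramification point, then $f=f_0+f_1s+Dh$, with $f_0,f_1$ holomorphic and independent of $s$.*

*Proof.* Weierstrass division gives $f=f^{(0)}+\kappa h^{(0)}$, with $f^{(0)}$ of the required form. Thus $f=f^{(0)}+Dh^{(0)}+\hbar\nabla h^{(0)}$, and we iterate. This also works at infinity, where $\kappa$ has a pole, $h^{(0)}$ has a compensating zero, and $\nabla$ is holomorphic and vanishes. If $\nabla$ vanishes at $z$, so do all the corrections.

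For uniqueness, suppose that $Dh$ is independent of $s$. Its lowest coefficient is $\kappa$ times that of $h$. This coefficient vanishes on $C$ and is independent of $s$, so it is zero. ∎

We regard $[f]$ as a function on $C$. Its coefficients are rational in the derivatives of $f$ and $\kappa$, so the bracket extends to meromorphic series, and $[Dh]=0$. If $\nabla\mathcal V=\kappa$, the bracket is the steepest descent average at $z$:
$$[f]=\int f\,e^{-\mathcal V/\hbar}ds\Big/\int e^{-\mathcal V/\hbar}ds. \tag{2.1}$$

We define
$$\psi_N=[G_N]=\rho^N+O(\hbar),\qquad \rho=L_1(0)/L_2(0).$$

A series on $C$ is *admissible* at a ramification point if it has the form $f_0+f_1[s]$, with $f_0,f_1$ holomorphic on $E$. Since $[s]=s+O(\hbar)$, the lowest coefficient of an admissible series is holomorphic. By Lemma 1, property (a) holds wherever $G_N$ is holomorphic.

Near a point $e\in E$, we write $f\equiv f'$ if $f-f'$ is the sum of a polynomial in $s$ with holomorphic coefficients and $D$ of a meromorphic series. Then $[f]-[f']$ is holomorphic at the finite unramified points over $e$.

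## 3. A preliminary computation

Write a tuple of matrices of size $N+1$ in blocks,
$$X=\begin{pmatrix}\tilde X&\eta\\ \chi&x\end{pmatrix},\qquad x\in U .$$

**Proposition 1.** *Let $\alpha,\beta\in U^*$ satisfy $m^{-1}(\alpha,\beta)\ne0$, and let $\mathcal L$ be the linear subspace $\alpha(\eta)=0$, $\beta(\chi)=0$. For every conjugation-invariant polynomial $f$ and every $s\neq0$,*
$$\Big\langle\frac{f}{\det(s-\alpha(X))}\Big\rangle_{N+1}
=\frac1{N!\,\big(\hbar\,m^{-1}(\alpha,\beta)\big)^N}\int_{\mathcal L}\frac{f\,\det\big(\beta(x)-\beta(\tilde X)\big)}{s-\alpha(x)}\,e^{-\operatorname{Tr}W/\hbar}.$$

*Proof.* The hypothesis says that $m$ pairs $\ker\beta$ and $\ker\alpha$ perfectly, so the Hessian on $\mathcal L$ is nondegenerate. Expanding in the interactions and in $1/s$, we may assume that $W$ is quadratic and compare Gaussian moments. These are rational in $(m,\alpha,\beta)$, so we may take $m$ real and positive definite and $\alpha$ real. We first prove the identity up to a factor independent of $f$ and $s$.

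**The case $\beta=\alpha$.** Integrate over hermitian matrices. If $a_1,\dots,a_{N+1}$ are the eigenvalues of $\alpha(X)$, then
$$\frac1{\det(s-\alpha(X))}=\sum_j\frac1{(s-a_j)\prod_{k\ne j}(a_j-a_k)} .$$
Apply Weyl's integration formula. By symmetry we may keep only the term $j=N+1$. We then undo Weyl's formula in the first $N$ eigenvalues. The ratio of the two Jacobians is $\det(\alpha(x)-\alpha(\tilde X))^2$, and one power of this cancels the denominator. This gives the identity up to a constant.

**Moving $\beta$.** Conjugation by $\begin{pmatrix}1&0\\ \varepsilon&1\end{pmatrix}$, for $\varepsilon\in\mathbb C^N$, preserves the subspace $\alpha(\eta)=0$. On this subspace it also preserves $f$, $\operatorname{Tr}W$, $\alpha(x)$ and the volume form. Let $v_1,\dots,v_N$ be the commuting vector fields which generate the action. By Cartan's formula the form
$$\Omega=f\,\alpha(x)^k\,e^{-\operatorname{Tr}W/\hbar}\;\iota_{v_1}\cdots\iota_{v_N}\mathrm{vol}$$
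is closed. Since $\delta\chi=\varepsilon(\tilde X-x)$, its restriction to $\mathcal L$ contributes the factor $\det(\beta(x)-\beta(\tilde X))$, up to a constant.

When $\mathcal L$ moves along a linear vector field, the restriction of $\Omega$ changes by the differential of a polynomial form times the Gaussian. So its integral is unchanged. The set of $\beta$ with $m^{-1}(\alpha,\beta)\neq0$ is connected, and the identity therefore holds up to a constant for all such $\beta$.

**The constant.** Take $f=1$ and compare coefficients of $s^{-N-1}$. The left side gives $1$. On the right, the average of $\det(\beta(x)-\beta(\tilde X))$ over $\tilde X$ is the Hermite polynomial ${:}\beta(x)^N{:}$. Its average against $\alpha(x)^N$ is $N!\,(\hbar\,m^{-1}(\alpha,\beta))^N$. ∎

## 4. The cubic story

In this section we prove (a)–(c) for three matrices. Here $e=p$, and
$$c(p,p^-,\cdot)=c(q,p,\cdot)=c(q^+,q,\cdot)=0.$$

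### 4.1 The curve $C$

Put
$$P_p(X)=c(p,q,X)+m(p,q),\qquad \ell_p(X)=c(p,p,X)+\tfrac12m(p,p),\qquad w_p=c(p,p,p).$$
Since $\sigma$ has no periodic points, the linear parts of $P_p$ and $\ell_p$ are nonzero. By cyclicity their kernels are $\langle p,q\rangle$ and $\langle p^-,q\rangle$. Thus $w_p$ vanishes exactly at the nine points where $p^-,p,q$ are collinear. Moreover
$$c(p,q,\cdot)=k_1\det(p,q,\cdot),\qquad c(q,q,\cdot)=k_2\det(p,q^+,\cdot),$$
with $k_1,k_2$ nowhere zero.

For scalar $x\in U$, the function $\ell_p(x)^2-w_p\xi_p(x)$ has derivatives $0$, $-w_pP_p(x)$ and $-w_pP_{p^-}(x)$ along $p$, $q$ and $p^-$. Hence
$$\ell_p(x)^2-w_p\,\xi_p(x)=\Delta_p-k_0\,P_{p^-}(x)P_p(x), \tag{4.1}$$
where
$$k_0=\frac{w_p}{c(p^-,p,q)},\qquad \Delta_p=\tfrac14m(p,p)^2+k_0\,m(p^-,p)\,m(p,q).$$
Comparing quadratic terms in (4.1) shows that $k_0$ is holomorphic on all of $E$.

Let $L=\mathcal O_E(1)$ and let $Y$ be the total space of $L^2$. Define
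$$\kappa=s^2-\Delta_p,\qquad \nabla=w_p^2\,\partial_s,\qquad G_N(p,s)=\Big\langle\frac{\det(s-\ell_p(X))}{\det P_p(X)}\Big\rangle_N ,$$
$$\mathcal N=L\otimes\sigma^*L^{-1},\qquad\gamma=\frac{\det m}{k_1k_2}.$$
The bundle $\mathcal N$ has infinite order because $\sigma$ does. Counting homogeneities shows that $G_N$ takes values in $\mathcal N^N$ and that $\gamma$ maps $\sigma^*\mathcal N$ to $\mathcal N$. The series $G_N$ is a polynomial in $s$, with poles only at the zeros $e_1,\dots,e_6$ of $m(p,q)$.

**Generality.** For general $m$, the $e_j$ are simple zeros, by Bertini's theorem, and they avoid $w_p=0$. At any fixed $p$, each of $m(p,p)$, $m(q,q)$ and $m(q,q^+)$ is linearly independent of $m(p,q)$ as a function of $m$. So for general $m$ none of them vanishes at any $e_j$.

Also, $\Delta$ has twelve simple zeros. Where $w_p\ne0$, the numbers $m(p,p^-)$, $m(p,p)$, $m(p,q)$ are independent coordinates and do not all vanish, so Sard's theorem applies. Where $w_p=0$, we will see in a moment that $\Delta_p$ is the square of a nonzero linear function of $m$. Thus $C$ is smooth and connected of genus 7, and $\nabla\neq0$ at its ramification points.

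**The marked points.** Take $p$ with $w_p=0$, and a point $y_\infty\in U$ with $P_p(y_\infty)=0$. The linear parts of $\ell_p$ and $P_p$ now have the same kernel. Hence $s_\infty=\ell_p(y_\infty)$ satisfies $s_\infty-\ell_p=\mu P_p$, with $\mu\ne0$ independent of $m$. By (4.1),
$$\Delta_p=s_\infty^2=\big(\tfrac12m(p,p)+\mu\,m(p,q)\big)^2.$$
At $z_\infty=(p,s_\infty)$ we have $\nabla=0$ and $G_N=\mu^NZ_N$. Lemma 1 gives (c).

For $p=e_j$, put
$$z_j=\big(p,-\ell_p(0)\big),\qquad \bar z_j=\big(p,\ell_p(0)\big),\qquad z_j'=\big(q,\ell_q(0)\big).$$
These are unramified points of $C$. The section $\rho=(s-\ell_p(0))/P_p(0)$ has a simple pole at $z_j$ and vanishes at $z_j'$.

### 4.2 The recursion

We work near $e_j$. Let $D_p$ be the operator $D$ on the fibre over $p$, and let $\partial_p$ be the derivative in $x$ along $p$. For any germ $h$, equation (4.1) gives
$$e^{-W(x)/\hbar}(D_ph)(\ell_p(x))=-\hbar w_p\,\partial_p\Big(e^{-W(x)/\hbar}h(\ell_p(x))\Big)-k_0P_{p^-}(x)P_p(x)\,e^{-W(x)/\hbar}h(\ell_p(x)). \tag{4.2}$$
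We will use this identity at $p$ and at $q$. In both cases the last term is divisible by $P_p(x)$.

**The slice.** Apply Proposition 1 to $G_{N+1}$, with $\alpha=c(p,q,\cdot)$, $\beta=c(q,q,\cdot)$, and $-m(p,q)$ as the spectral parameter. On $\mathcal L$ we have $\chi=p\chi_1+q^+\chi_2$ and $\eta=p\eta_1+q\eta_2$. A row along $u$ and a column along $v$ are coupled in $\operatorname{Tr}W$ through $c(v,u,\tilde X)+c(u,v,x)+m(u,v)$. Therefore
$$\operatorname{Tr}W(X)=\operatorname{Tr}W(\tilde X)+W(x)+\begin{pmatrix}\chi_1&\chi_2\end{pmatrix}\begin{pmatrix}\ell_p(\tilde X)+\ell_p(x)&P_p(x)\\ *&P_q(\tilde X)\end{pmatrix}\begin{pmatrix}\eta_1\\ \eta_2\end{pmatrix}.$$
At the origin, Jacobi's identity for minors shows that this $2\times2$ matrix has determinant $\gamma\,m^{-1}(\alpha,\beta)$. So
$$G_{N+1}=\frac{(-\gamma)^N}{N!\,\hbar^N}\int d\tilde X\,dx\,d\chi\,d\eta\;\frac{\det(s-\ell_p(X))\,\det(\ell_q(x)-\ell_q(\tilde X))}{P_p(x)}\,e^{-\operatorname{Tr}W/\hbar}.$$

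Multiply the upper right entry $P_p(x)$ of the matrix by a parameter $\theta\in[0,1]$. The Hessian stays nondegenerate near $e_j$, since $m(p,p)\,m(q,q^+)\ne0$ there. Differentiating in $\theta$ cancels the denominator $P_p(x)$, so the derivative is holomorphic. We may therefore set $\theta=0$ modulo holomorphic terms.

**The Gaussian integral.** The matrix is now triangular. Write $y=\ell_p(x)$ and $\tilde\ell=\ell_p(\tilde X)$. The last column of $\ell_p(X)$ is $w_p\eta_1$, which contracts only with $\chi_1$. By the Schur complement formula, integrating $\det(s-\ell_p(X))$ over $\chi$ and $\eta$ gives
$$\frac{J}{\det P_q(\tilde X)}\Big(s-y-\hbar w_p^2\operatorname{Tr}\frac1{(s-\tilde\ell)(y+\tilde\ell)}\Big),\qquad J=\frac{\det(s-\tilde\ell)}{\det(y+\tilde\ell)} .$$

Write $J=(-1)^N+(s+y)J_1$, with $J_1$ polynomial in $s$. Then
$$(\partial_s-\partial_y)J_1=J\operatorname{Tr}\frac1{(s-\tilde\ell)(y+\tilde\ell)} .$$
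So the expression above equals
$$\frac{(-1)^N(s-y)+(s^2-\Delta_p-\hbar w_p^2\partial_s)J_1-(y^2-\Delta_p-\hbar w_p^2\partial_y)J_1}{\det P_q(\tilde X)} .$$
The second term lies in the image of $D$. The third contributes a holomorphic series, by (4.2), because $P_p(x)$ and $\ell_q(x)$ are constant along $p$. Integrating the first term over $\tilde X$, we obtain
$$G_{N+1}(p,s)\equiv\frac{\gamma^N}{N!\,\hbar^N}\int dx\,e^{-W(x)/\hbar}\,\frac{s-\ell_p(x)}{P_p(x)}\;G_N\big(q,\ell_q(x)\big). \tag{4.3}$$

**Reduction at $q$.** The factor $(s-\ell_p(x))/P_p(x)$ is constant along $q$. By (4.2) at $q$, adding to $G_N(q,\cdot)$ a term $D_qh$ with $h$ holomorphic changes (4.3) only by a holomorphic series. So we may replace $G_N(q,\cdot)$ by its bracket near $z_j'$, which does not depend on $x$. The remaining integral is $G_1$, and therefore
$$G_{N+1}\equiv\frac{\gamma^N}{N!\,\hbar^N}\;G_1\cdot(\psi_N\circ\varphi_j). \tag{4.4}$$
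Here $\psi_N\circ\varphi_j$ is regarded as a function on $E$ near $e_j$. Taking the bracket at $z_j$ proves (b).

For (a), it remains to consider $\bar z_j$. There $[s]-s=Dh$ for a germ $h$ at $s=\ell_p(0)$. Hence
$$\psi_1=\int dx\,e^{-W(x)/\hbar}\,\frac{(D_ph)(\ell_p(x))}{P_p(x)}$$
is holomorphic by (4.2). By (4.4), every $\psi_N$ is holomorphic at $\bar z_j$. This proves (a).

**A check.** Take $N=1$ in (4.3), at order $\hbar^0$. The left side is $(s-\ell_p(0))^2/m(p,q)^2$. Modulo $\kappa$, its leading pole is $-m(p,p)(s-\ell_p(0))/m(p,q)^2$. On the right the leading pole comes from one contraction of $\alpha(x)$ with $\beta(x)$. It has the same value, because $\gamma\,m^{-1}(\alpha,\beta)=m(p,p)\,m(q,q^+)$ at $e_j$.

## 5. The quartic story

In this section we prove (a)–(c) for two matrices. Here $e=(p,q)$, and we write $[u,v]=\det(u,v)$ for $u,v\in U$.

### 5.1 The curve $C$

In two variables, $t$ is symmetric and $c$ is invariant under reversal. It follows that
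$$c(a,b,u,v)-c(a,b,v,u)=h\,[a,b][u,v] \tag{5.1}$$
for a constant $h$, which is nonzero for general $c$. Since $E$ is smooth, the matrix $c(q,p,\cdot,\cdot)$ has rank one. Thus
$$c(q,p,u,v)=k\,[p^-,u][q^+,v], \tag{5.2}$$
with $k$ nowhere zero.

Each coincidence $p_i=p_{i+1}$ or $p_i=p_{i+2}$ makes the sequence $(p_i)$ symmetric under a reflection. Two of them would make it periodic, so at most one occurs at any $e$.

Let $Y$ consist of the triples $(e,s_-,s_+)$ such that
$$\Lambda:=t(p^-,p,q)+h\big([p,p^-]\,s_+-[q,p]\,s_-\big)=0 .$$
This is a bundle of affine lines, with vertical vector field $\partial=[q,p]\,\partial_{s_+}+[p,p^-]\,\partial_{s_-}$. Where $p^-\neq q$, let $\hat x\in U$ be the point with $[p^-,\hat x]=s_-$ and $[q,\hat x]=s_+$. Define
$$\kappa=[q,p^-]\,\xi_p(\hat x),\qquad\nabla=-[q,p^-]\,\partial,\qquad G_N=\Big\langle\frac{\det(s_--[p^-,X])}{\det(s_+-[q,X])}\Big\rangle_N,$$
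$$\mathcal N=(p^-)^*\mathcal O(1)\otimes q^*\mathcal O(-1),\qquad\gamma=\frac{\det m}{k}.$$
Again $\mathcal N$ has degree zero and infinite order. On the completed surface, $G_N$ is holomorphic away from the closure $T$ of $\{s_+=0\}$.

**Regularity of $\kappa$.** Let $I$ be the span of the noncommutative polynomials which have $[p^-,X]-s_-$ as a left factor or $[q,X]-s_+$ as a right factor. Consider the following functional: expand about $\hat x$, and evaluate the quadratic part with first letter $p^-$ and second letter $q$. This functional kills $I$. By (5.1), its value on $\xi_p$ is $\Lambda$.

Near a point where $p^-=q$, choose coordinates with $[q,X]=X_1$ and $[p^-,X]=X_1+\epsilon X_2$, where $\epsilon=[q,p^-]$. Modulo $I$, replace each final $X_1$ by $s_+$ and each initial $X_1$ of a longer word by $s_--\epsilon X_2$. This reduces $\xi_p$ to a combination of $X_2X_iX_2$, $X_2^2$, $X_2$ and $1$, with holomorphic coefficients.

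The cubic terms vanish, because $c(p,p^-,\cdot,q)=0$. The coefficient of $X_2^2$ is then a unit times $\Lambda$. So on $Y$ the value $\xi_p(\hat x)$ is affine in $X_2(\hat x)=(s_--s_+)/\epsilon$, and $\kappa$ is holomorphic.

### 5.2 A normal form

Put $g=c(p,q,p,q)=k[p^-,q][q^+,p]$, and suppose that $g\,[p,q]\ne0$. Write $X=Ap+Bq$. We claim that
$$\operatorname{Tr}W=\operatorname{Tr}\Big(V_1(A)+V_2(B)+\frac g2Q^2\Big),\qquad Q=AB+a_2A^2+a_1A+b_2B^2+b_1B+Q_0, \tag{5.3}$$
for polynomials $V_1,V_2$ of degree at most four.

Only the mixed words have to be matched. The words $A^3B$ and $AB^3$ give $ga_2=c(p,p,p,q)$ and $gb_2=c(p,q,q,q)$. The word $A^2B^2$ requires $ga_2b_2=c(p,p,q,q)$, which is the equation of $E$. The remaining conditions are
$$g(a_1+a_2b_1)=t(p,p,q),\qquad g(b_1+b_2a_1)=t(p,q,q),\qquad g(Q_0+a_1b_1)=m(p,q).$$
By (5.1) and (5.2),
$$g(1-a_2b_2)=h[p,q]^2,\qquad [p^-,X]=[p^-,q](B+a_2A),\qquad[q^+,X]=[q^+,p](A+b_2B).$$
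So these conditions have the unique solution
$$a_1=\frac{t(p^-,p,q)}{h[p,q][p^-,q]},\qquad b_1=\frac{t(p,q,q^+)}{h[q,p][q^+,p]},\qquad Q_0=\frac{\Theta}{g\,h^2[p,q]^2},$$
where
$$\Theta=h^2[p,q]^2\,m(p,q)+k\,t(p^-,p,q)\,t(p,q,q^+).$$
The section $\Theta$ has degree 12. Its zeros will be the points $e_j$.

**The fibres over $e$ and $\sigma e$.** Put
$$R_1(s)=B+a_2(A+s)+a_1,\qquad R_2(y)=A+b_2(B+y)+b_1,$$
and write $V[u,v]=(V(u)-V(v))/(u-v)$. Differentiating (5.3) gives
$$\xi_p=V_1'(s)+g\,R_1(s)\,Q+\big(V_1'[A,s]+ga_2Q\big)(A-s),$$
$$\xi_q=V_2'(y)+g\,Q\,R_2(y)+(B-y)\big(V_2'[B,y]+gb_2Q\big).$$

The first identity says that $\xi_p$ is congruent to $V_1'(s)$ modulo $I$, if we take $s_+=[q,p]s$ and $[p^-,X]-s_-=[p^-,q]R_1(s)$. Hence these values parametrize the fibre of $Y$ over $e$, with $\partial=\partial_s$, and
$$D=[q,p^-]\big(V_1'(s)+\hbar\partial_s\big),\qquad G_N=\Big(\frac{[q,p^-]}{[q,p]}\Big)^N\Big\langle\frac{\det R_1(s)}{\det(s-A)}\Big\rangle_N . \tag{5.4}$$
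In the same way $y$ parametrizes the fibre over $\sigma e$, with $\partial=-\partial_y$, and there
$$D=[q^+,p]\big(V_2'(y)-\hbar\partial_y\big),\qquad G_N=\Big(\frac{[q,p]}{[q^+,p]}\Big)^N\Big\langle\frac{\det(y-B)}{\det R_2(y)}\Big\rangle_N . \tag{5.5}$$
Since $W$ has no linear term,
$$V_1'(0)=-ga_1Q_0,\qquad V_2'(0)=-gb_1Q_0. \tag{5.6}$$

Let $\kappa_i$ be the coefficient of $s^i$ in $\kappa$. From (5.2)–(5.4),
$$\kappa_3=[q,p^-]\,c(p,p,p,p)+2k\,[p^-,p]^2[q^+,p].$$
This is nonzero where $p^-=q$. It is also nonzero where $p=q$ or $p=p^-$, as one sees by evaluating $c(p,p,p,p)$ with (5.2) at $e$ or at $\sigma^{-1}e$.

### 5.3 Generality and the marked points

Let $\Xi\subset E$ be the finite set where $[p,q]\,g\,\kappa_3=0$. It depends only on $c$. For general $t$ and $m$ the following hold.

1. The product $t(p^-,p,q)\,t(p,q,q^+)$ has no zero in $\Xi$ and no zero in common with $m(p,q)$. The zeros $e_1,\dots,e_{12}$ of $\Theta$ are simple and lie outside $\Xi$.
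2. The curve $C$ does not meet $T$ over $\Xi$. Outside $\Xi$, we have $V_1''(0)\neq0$ where $a_1Q_0=0$, and $V_2''(0)\ne0$ where $Q_0=0$.
3. The curve $C$ is smooth and irreducible. Its ramification points are simple and finite, and $\nabla\neq0$ at each of them.

To check these, note that $m$ enters $\kappa$ only through the term
$$m(p,\;s_+p^--s_-q). \tag{5.7}$$

For 1, choose $t$ first. Then apply Sard's theorem to $\Theta$, which depends nontrivially on $m$ wherever $p\ne q$.

For 2, consider a point of $\Xi$. If $p=q$, then $s_+$ is a nonzero constant on the fibre. So $T$ meets this fibre only at infinity, which is not on $C$. If $p\ne q$, then $T$ meets the fibre at a finite point with $s_-\neq0$, and (5.7) makes $\kappa$ nonzero there. The conditions on the second derivatives hold because $m(p,p)$, $m(p,q)$ and $m(q,q)$ are independent when $p\neq q$.

For 3, first consider a zero of $\kappa_3$. Adding $[q,\cdot]^3$ to $t$ leaves that fibre unchanged and adds $[q,p^-][q,p]s_+^2$ to $\kappa$. So $\kappa_2\ne0$ there for general $t$, and $C$ is unramified at infinity.

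On each fibre, (5.7) adds an arbitrary affine function of $s$ to $\kappa$, unless $[q,p^-]\,t(p^-,p,q)=0$. A triple root is therefore a condition of codimension two on $m$. On the finitely many exceptional fibres, (5.7) adds the multiples of one nonconstant affine function, and the general $\kappa$ has simple roots.

The linear system has no fixed component, and its finite base points lie on the exceptional fibres. It is not composed with a pencil, since (5.7) defines a dominant map to $\mathbb P(\mathrm{Sym}^2U)$. Bertini's theorems now give 3.

The coefficient $\kappa_i$ has degree $6+2i$ on $E$. So the discriminant of $\kappa$ has degree 36, and $C$ has genus 19.

**The marked points.** Let $z_\infty$ be the point at infinity over a zero of $\kappa_3$. There $\nabla=0$ and $G_N=([p,p^-]/[q,p])^NZ_N$, and the ratio is finite and nonzero. Lemma 1 gives (c).

Let $z_j$ be the point $s=0$ over $e_j$, and let $z_j'$ be the point $y=0$ over $\sigma e_j$. By (5.6) and condition 2, they are unramified points of $C$. By condition 1, we have $m(p,q)=ga_1b_1\ne0$ at $e_j$. It follows from (5.4)–(5.6) that $\rho$ has a simple pole at $z_j$ and vanishes at $z_j'$.

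### 5.4 The recursion

By (5.6), the curve $C$ meets $T$ only at the $z_j$ and over the zeros of $a_1$. We work near any one of these points. In each case $m(p,q)\ne0$.

**The slice.** Apply Proposition 1 with $\alpha=A$ and $\beta=B$. Then $m^{-1}(\alpha,\beta)=-m(p,q)/([p,q]^2\det m)$, and on $\mathcal L$
$$A=\begin{pmatrix}\tilde A&0\\ \chi&x\end{pmatrix},\qquad B=\begin{pmatrix}\tilde B&\eta\\0&y\end{pmatrix},\qquad Q=\begin{pmatrix}\tilde Q&\tilde R_2\,\eta\\ \chi\tilde R_1&K\end{pmatrix}.$$
Here $\tilde R_1$ and $\tilde R_2$ are $R_1(x)$ and $R_2(y)$ evaluated on $\tilde X$, and $K=Q(x,y)+\chi\eta$. Thus
$$\operatorname{Tr}W(X)=\operatorname{Tr}W(\tilde X)+V_1(x)+V_2(y)+g\,\chi\tilde R_1\tilde R_2\,\eta+\tfrac g2K^2 .$$
The difference $\det R_1(s)-\det R_1(x)$ is divisible by $s-x$. Therefore
$$\Big\langle\frac{\det R_1(s)}{\det(s-A)}\Big\rangle_{N+1}\equiv c_N\int\frac{\det R_1(x)\,\det(y-\tilde B)}{s-x}\,e^{-\operatorname{Tr}W/\hbar},\qquad c_N=\frac{(-[p,q]^2\det m)^N}{N!\,\hbar^N}, \tag{5.8}$$
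where the measure is $d\tilde X\,dx\,dy\,d\chi\,d\eta$.

**Integration by parts.** Consider the polynomial vector field
$$v=\det\tilde R_1\;\partial_x-a_2\,\big(\chi\operatorname{adj}\tilde R_1\big)\cdot\partial_\chi .$$
Since $\partial_x\tilde R_1=a_2$, it has divergence zero and annihilates $\chi\tilde R_1$. Moreover
$$v(K)=\det\tilde R_1\cdot(y+2a_2x+a_1)-a_2\,\chi\operatorname{adj}(\tilde R_1)\,\eta=\det R_1(x).$$

Introduce the series
$$\mathcal E(K)=\sum_{i\ge0}\frac{(2i-1)!!\,(-\hbar/g)^i}{K^{2i+1}},\qquad\text{for which}\qquad \hbar\,\partial_K\Big(e^{-gK^2/2\hbar}\,\mathcal E(K)\Big)=-g\,e^{-gK^2/2\hbar}. \tag{5.9}$$
Where $Q_0\neq0$, the total derivative
$$v\Big(\frac{\mathcal E(K)\det(y-\tilde B)}{s-x}\,e^{-\operatorname{Tr}W/\hbar}\Big)$$
integrates to zero. We also have
$$\big(\hbar\partial_x-V_1'(x)\big)\frac1{s-x}=V_1'[s,x]-\big(V_1'(s)+\hbar\partial_s\big)\frac1{s-x},$$
and the last term lies in the image of $D$. Hence (5.8) becomes
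$$\Big\langle\frac{\det R_1(s)}{\det(s-A)}\Big\rangle_{N+1}\equiv\frac{c_N}g\int V_1'[s,x]\;\mathcal E(K)\,\det\tilde R_1\,\det(y-\tilde B)\;e^{-\operatorname{Tr}W/\hbar}. \tag{5.10}$$
The right side is a polynomial in $s$ whose coefficients have poles only where $Q_0=0$. So $\psi_{N+1}$ has no pole on $T$ over the zeros of $a_1$. This proves (a).

**The poles at $e_j$.** In (5.10), replace $K$ by $Q(x,y)+\theta\chi\eta$, both in $\mathcal E$ and in the exponent. The coefficient of $\chi\eta$ in the Hessian is $g(a_1b_1+\theta Q_0)$, which is nonzero near $e_j$ for all $\theta\in[0,1]$. By (5.9), the derivative in $\theta$ is holomorphic. So we may set $\theta=0$.

The integral over $\chi$ and $\eta$ now gives $g^{-N}/(\det\tilde R_1\det\tilde R_2)$. The right side of (5.10) becomes
$$\frac{c_N}{g^{N+1}}\int dx\,dy\;e^{-W(x,y)/\hbar}\;V_1'[s,x]\;\mathcal E\big(Q(x,y)\big)\,\Big\langle\frac{\det(y-B)}{\det R_2(y)}\Big\rangle_N . \tag{5.11}$$

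The last factor is holomorphic at $z_j'$, since $b_1\ne0$. Suppose that we add to it a term $(V_2'(y)-\hbar\partial_y)f(y)$ with $f$ holomorphic. After integration by parts in $y$, the derivative falls on $e^{-gQ^2/2\hbar}\mathcal E(Q)$. By (5.9), the change in (5.11) is holomorphic.

By (5.5) we may therefore replace the last factor by its bracket near $z'_j$. The remaining integral is (5.11) with $N=0$. The constants from (5.4), (5.5) and (5.8) combine to
$$-\frac{[p,q]^2\det m}{g}\cdot\frac{[q,p^-]}{[q,p]}\cdot\frac{[q^+,p]}{[q,p]}=\frac{\det m}{k}=\gamma .$$
We obtain (4.4) for the quartic model, and this proves (b).

## 6. Solving the recursion

### 6.1 Uniqueness

Suppose that two series satisfy the conditions (a) and (b) imposed on $\psi_{N+1}$. Their difference is admissible at the ramification points and holomorphic elsewhere. Its lowest coefficient is then a holomorphic section of $\pi^*\mathcal N^{N+1}$.

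This bundle has degree zero. It is nontrivial, because its norm is a positive power of $\mathcal N$. So it has no nonzero holomorphic sections, and the two series agree. This completes the proof of Theorem 1. ∎

The leading term $\rho$ has simple poles at the $r$ points $z_j$ and no other poles. It vanishes at the $r$ points $z_j'$. Since it is a section of a bundle of degree zero,
$$\operatorname{div}\rho=\sum_j(z_j'-z_j). \tag{6.1}$$

### 6.2 The closed formula

We now prove Corollary 1. In the cubic case, divide the polynomial $G_N$ by $D$ to get a remainder $f_N+g_Ns$. For $y\in U$ put
$$H_N(p,y)=f_N(p)+g_N(p)\,\ell_p(y).$$
This is a meromorphic section of $\mathcal N^N$ on $E$, with poles only at the $e_j$. As in Section 4.2, we may replace $G_N$ by its remainder in (4.3). So at each $e_j$, the section $H_{N+1}(p,y)$ has the same principal part as
$$\frac{\gamma(p)^N}{N!\,\hbar^N}\int dx\,e^{-W(x)/\hbar}\,\frac{c(p,p,y-x)}{P_p(x)}\,H_N(\sigma p,x).$$

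Let $\lambda$ be a flat coordinate on $E$ and $\vartheta$ the odd theta function. Choose $\nu$ so that sections of $\mathcal N$ have the multipliers of $\vartheta(\lambda+\nu)/\vartheta(\lambda)$. The Cauchy kernel of $\mathcal N^k$ is
$$K_k(p,p')=\frac{\vartheta'(0)\,\vartheta(\lambda-\lambda'+k\nu)}{\vartheta(\lambda-\lambda')\,\vartheta(k\nu)}\,d\lambda'.$$
By the residue theorem, a meromorphic section $f$ of $\mathcal N^k$ is the sum of the residues of $K_k(p,\cdot)f$ at the poles of $f$. Starting from $H_0=1$ and using (c), we find
$$\boxed{\;Z_N=\mu^{-N}\sum_{j_1,\dots,j_N=1}^{6}\ \operatorname*{Res}_{p_k=e_{j_k}}\int\prod_{k=1}^N\frac{\gamma(p_k)^{k-1}\,K_k(\sigma p_{k+1},p_k)}{(k-1)!\,\hbar^{k-1}}\;\frac{c(p_k,p_k,x_{k+1}-x_k)}{P_{p_k}(x_k)}\;e^{-W(x_k)/\hbar}\,dx_k\;} \tag{6.2}$$
Here $p_1,\dots,p_N$ are independent points of $E$, and the $x_k\in\mathbb C^3$ are scalars. At the end of the chain we set $\sigma p_{N+1}=\pi(z_\infty)$ and $x_{N+1}=y_\infty$. The integrals are expanded before the residues are taken. ∎

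### 6.3 The algorithm

We now prove Corollary 2. We count operations in $\mathbb C$, and we allow the solution of polynomial equations of bounded degree.

The coefficient of $\hbar^n$ in $\log Z_N$ is a sum over connected ribbon graphs with at most $2n$ vertices and at most $n+2$ faces. So it has degree at most $2n$ in $(c,t)$ and at most $n+2$ in $N$.

All nondegenerate forms $m$ are equivalent under $GL(U)$. We can therefore choose a line through $W$, with $m$ fixed, all but countably many of whose points are general. By interpolation it suffices to treat $2n+1$ general points of this line, and $N\le n+2$. For each point we proceed as follows.

1. Compute the scalar integral $\psi_1$ to order $\hbar^{n+(n+2)^2}$.
2. Given $\psi_N$, compute the coefficients of $\psi_{N+1}$ in increasing order. The principal parts at the $z_j$ are given by (b). At a ramification point, the principal part of $f_0+f_1[s]$ at each order is fixed by the lower orders. By Theorem 1, exactly one section has these principal parts.
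3. Read off $Z_N$ from (c).

The step from $N$ to $N+1$ loses $N$ orders in $\hbar$, so the initial precision suffices.

The coefficient of $\hbar^k$ in $G_N$ has poles of order at most $N+2k$. Each step of the division in Lemma 1 raises pole orders by a bounded amount. Together with (6.1), this shows that the coefficient of $\hbar^k$ in $\psi_N/\rho^N$ is a rational function on $C$ with poles of order $O(N+k)$ at a fixed finite set.

Every step is therefore either linear algebra in a Riemann–Roch space of polynomial dimension, or arithmetic with truncated power series in a bounded number of variables. ∎

## 7. The planar limit

In this section we prove Theorem 2. The two models are treated together.

### 7.1 The local potentials

Let $\lambda$ be a flat coordinate on $E$ centred at $e_j=\pi(z_j)$. In the cubic case, let $v_j(\lambda)$ be the critical value of $W(x)$ on the plane $P_p(x)=0$. In the quartic case, let it be the critical value of $V_1(x)+V_2(y)$. In both cases we take the critical point near the origin.

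**Lemma 2.** *We have $v_j(0)=v_j'(0)=0$ and $v_j''(0)\neq0$. There is a holomorphic series $u(\lambda,\hbar)$ with $u(0,0)\ne0$ such that the principal part of $\psi_1$ at $z_j$ is*
$$\int\frac{u(\lambda',\hbar)\,e^{-v_j(\lambda')/\hbar}}{\lambda-\lambda'}\,d\lambda' .$$

*Proof.* Up to holomorphic terms, $\psi_1$ is an integral over $\zeta\in\mathbb C^3$ of the form
$$\int e^{-\mathcal W(\zeta)/\hbar}\,\frac{f(\lambda,\zeta,\hbar)}{P(\lambda,\zeta)}\,d\zeta,$$
where $f$ is a unit and $P(\lambda,0)$ has a simple zero. In the cubic case this is the definition of $\psi_1$. In the quartic case use (5.11), and write $\mathcal E(Q)$ as the average of $1/(Q+\tau/\sqrt g)$ with weight $e^{\tau^2/2\hbar}$. Then $\mathcal W=W-\tau^2/2$.

By Weierstrass division, $f/P$ differs by a holomorphic term from $\tilde f(\zeta,\hbar)/(\lambda-\lambda(\zeta))$. Here $\tilde f$ is a unit, and $\lambda(\zeta)$ is a submersion whose fibres are the surfaces $P(\lambda,\cdot)=0$.

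On the central fibre, the Hessian of $\mathcal W$ is $\operatorname{diag}(m(p,p),m(q,q))$ or $\operatorname{diag}(V_1''(0),V_2''(0))$. It is nondegenerate, so we can integrate along the fibres, and the critical value on a fibre is $v_j$. Finally $v_j''(0)\ne0$, because the full Hessian is nondegenerate. ∎

### 7.2 The loop equations

Suppose that $L_1(0)L_2(0)\ne0$. Then $\log(G_N/Z_N)$ is $N\log(L_1(0)/L_2(0))$ plus a sum of connected ribbon graphs, each with at least one vertex from the determinants. By Euler's formula, the coefficient of $\hbar^k$ has degree at most $k+1$ in $N$. So $\hbar\log(G_N/Z_N)$ is a power series in $S$ and $\hbar$. Call its value at $\hbar=0$ by the name $\Phi^0$.

By (2.1), the series $\hbar\log(\psi_N/Z_N)$ has the same form, and its value at $\hbar=0$ is
$$\Phi(z)=\mathcal V(z)+\operatorname*{crit}_s\big(\Phi^0-\mathcal V\big). \tag{7.1}$$
Theorem 1 and (6.1) show that
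$$\Phi=S\log\rho+\sum_{k\ge2}S^k\Phi_k,\qquad\Phi_k(z_\infty)=0, \tag{7.2}$$
where each $\Phi_k$ is a rational function on $C$ with poles only at the $z_j$, the $z_j'$ and the ramification points.

We attach two local functions $\Phi^\pm$ on $E$ to each special point.

- At a ramification point, they are the values of $\Phi-\mathcal V$ on the two sheets.
- At $z_j$, they are $\Phi^+=\Phi$ and $\Phi^-=\Phi\circ\varphi_j+S\log\gamma-v_j$.

Put $\omega_\pm=d\Phi^\pm/d\lambda$. We claim that, order by order in $S$,
$$\omega_++\omega_-\quad\text{and}\quad(\omega_+-\omega_-)^2\quad\text{are holomorphic in }\lambda. \tag{7.3}$$
These are linear and quadratic loop equations, of the kind studied in [3].

**At a ramification point.** Here $L_1(0)L_2(0)\neq0$ and $\nabla\ne0$, so $\Phi^0-\mathcal V$ is holomorphic. By Weierstrass preparation, its two critical points are the roots of a monic quadratic in $s$ with holomorphic coefficients. By (7.1), the $\omega_\pm$ are the values of $\partial_\lambda(\Phi^0-\mathcal V)$ at these roots. This gives (7.3).

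**At $z_j$.** Fix $N$. Using (6.1), factor
$$\frac{\psi_{N+1}}{Z_{N+1}}=\lambda^{-N-1}e^{\alpha_++\alpha_-},\qquad\frac{\gamma^N\,\psi_N\circ\varphi_j}{Z_N}=\lambda^Ne^{\beta_++\beta_-},$$
where $\alpha_+,\beta_+$ are holomorphic and $\alpha_-,\beta_-$ contain only negative powers of $\lambda$. Since $\psi_N$ is holomorphic at $z_j'$, the series $\Pi=\lambda^Ne^{\beta_-}$ is a monic polynomial of degree $N$.

Multiply (b) by $e^{-\alpha_+}$ and take principal parts. By Lemma 2,
$$h_N\,\lambda^{-N-1}e^{\alpha_-}=\int\frac{\Pi(\lambda')\,\varpi(\lambda')}{\lambda-\lambda'}\,d\lambda',$$
where
$$\varpi=u\,e^{-v_j/\hbar+\beta_+-\alpha_+},\qquad h_N=N!\,\hbar^N\,\frac{Z_{N+1}}{Z_N}.$$
Thus $\Pi$ is the $N$th monic orthogonal polynomial for the weight $\varpi$, and $h_N$ is its squared norm.

By Heine's formulas, $\Pi$ is the average of $\det(\lambda-M)$ in the one-matrix model of size $N$ with weight $\varpi$. Likewise $\lambda^{-N-1}e^{\alpha_-}$ is the average of $\det(\lambda-M)^{-1}$ in size $N+1$. The coefficients in these identities are polynomial in $N$, so we may pass to the planar limit. We get
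$$\Phi^+=\Phi^+_{\rm hol}-\mathcal G,\qquad \Phi^-=\Phi^-_{\rm hol}+\mathcal G .$$
Here $\Phi^\pm_{\rm hol}$ are holomorphic, and $\mathcal G$ is the planar value of $\hbar\operatorname{Tr}\log(\lambda-M)$ for the potential
$$v=\Phi^+_{\rm hol}-\Phi^-_{\rm hol}=v_j+O(S).$$

So $\Phi^++\Phi^-$ is holomorphic, and $\omega_+-\omega_-=v'-2\mathcal G'$. The square of the latter is holomorphic, by the loop equation of the one-matrix model [5]. This gives (7.3).

**Uniqueness.** Suppose that two series of the form (7.2) satisfy (7.3), and that they first differ by $S^k\delta$.

At $z_j$, both $\delta\omega_++\delta\omega_-$ and $v_j'\,(\delta\omega_+-\delta\omega_-)$ are holomorphic. So $d\delta$ has at most simple poles at $z_j$ and $z'_j$. An exact differential has no residues, so $\delta$ is holomorphic at these points.

At a ramification point, write $\lambda=\zeta^2$. Since $C$ is smooth, $\omega_+-\omega_-$ has a simple zero in $\zeta$ when $S=0$. The two equations then say that the even and odd parts of $\delta$ are holomorphic.

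Thus $\delta$ is constant, and it vanishes at $z_\infty$.

### 7.3 The spectral curve and its periods

The number of rooted planar maps grows at most exponentially with the number of edges. So $\Phi^0$ converges for small $S$, on compact sets where $L_1(0)L_2(0)\neq0$. By (7.1), the series $\Phi$ converges on small circles around the special points. By the maximum principle it converges outside these circles, and the functions in (7.3) converge inside them.

Remove the discs bounded by these circles from $C$, and glue in the local curves
$$(\omega-\omega_+)(\omega-\omega_-)=0 .$$
At a ramification point the local curve is again a disc. At $z_j$ its discriminant is
$$v_j'(\lambda)^2-4S\,v_j''(0)+O(S\lambda,S^2),$$
which has two simple zeros for small $S\neq0$. So the local curve is an annulus which joins the circle around $z_j$ to the circle around $z_j'$. The resulting surface has genus $g(C)+r$.

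Let $\lambda_*$ be either of the two zeros. In the one-cut solution of the one-matrix model [5], the planar limit of $\hbar\log h_N$ is the value of $2\mathcal G-v$ at the end of the cut. By the definition of $h_N$, the same limit is $F_0'(S)+S\log S-S$. With compatible branches of the logarithms, we conclude that
$$S=-\frac1{2\pi i}\oint\omega_+\,d\lambda,\qquad F_0'(S)+S\log S-S=\big(\Phi^--\Phi^+\big)(\lambda_*). \tag{7.4}$$
The functions $\Phi^\pm$ are primitives of the two branches of $\omega\,d\lambda$, so the second expression is a period through the neck. These are the special geometry relations of Dijkgraaf and Vafa. This completes the proof of Theorem 2. ∎

## 8. Future directions

Symmetric potentials can fail our generality conditions. For an even quartic potential, such as that of the eight-vertex model, some of the twelve points $e_j$ collide. For Ferrari's symmetrized potentials $\sigma$ has finite order. Corollary 2 reaches these models by specialization, but a direct description of the limiting curves is needed to study their critical behaviour.

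Can the recursion be extended to several cuts, and to convergent integrals? Are the higher $F_g$ given by topological recursion on the spectral curve? Etingof and Ginzburg [9] have a third family of algebras, of weighted degree six, which contains the $E_8$ superpotential. We expect it to be governed by a cover of $E$ of degree five.

Finally, Proposition 1 holds for every multi-matrix model. The two families treated here are special because their Jacobi algebras have a compact curve of lines. It would be interesting to classify the superpotentials with this property, and to see whether they are exactly the solvable ones.
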